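# Rank one and mixing in the analytic and smooth categories.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a real analytic special flow over a diffeomorphism of the two torus, and a $C^\infty$ area preserving diffeomorphism of the two torus, each uniquely ergodic, mixing and of rank one. We also prove that over a translation of $\mathbb T^d$ no ceiling function of class $C^d$ gives a mixing flow of rank one.

## 1. Introduction.

### 1.1. Rank one and mixing.

A mixing system of rank one has simple spectrum, is mixing of all orders and has minimal self joinings [Ka, Ki, Ry]. The first examples came from cutting and stacking, with random spacers [O, P] or with staircases [A]. Fayad [F2] found the first differentiable ones. They are special flows over translations of $\mathbb T^2$ with a $C^1$ ceiling function, and he remarks that more derivatives can be gained on tori of higher dimension.

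Smooth mixing systems with related properties have been built since. Trujillo [T] obtained maps with loosely Bernoulli square. The preprint [OA] gives a $C^\infty$ diffeomorphism of $\mathbb T^3$ with simple Lebesgue spectrum. Wang, Yu and Zhou [WYZ] obtain mixing $C^\infty$ limits of conjugates of a rotation on the disc and on tori, and announce analytic ones on $\mathbb T^2$. These results do not give rank one. To our knowledge, no $C^\infty$ volume preserving flow or diffeomorphism was known to be both mixing and of rank one.

**Theorem 1.1.** *There exist a uniquely ergodic, area preserving, real analytic diffeomorphism $F$ of $\mathbb T^2$, homotopic to the identity, and a positive real analytic function $\varphi$, such that the special flow over $F$ under $\varphi$ is mixing and of rank one. Both $F$ and $\varphi$ extend holomorphically to $\mathbb C^2$.*

**Theorem 1.2.** *There exists a uniquely ergodic, area preserving $C^\infty$ diffeomorphism of $\mathbb T^2$ that is mixing and of rank one.*

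Theorem 1.1 gives an analytic flow without fixed points on a three torus. Both dimensions are the lowest possible, since circle diffeomorphisms are not mixing, and neither are smooth area preserving flows on surfaces without fixed points [Ko]. Theorem 1.2 does not follow from Theorem 1.1: a mixing rank one map commutes only with its powers [Ki], so it is never a time map of a flow.

The base in Theorem 1.1 is not a translation, and this cannot be avoided.

**Theorem 1.3.** *If $\varphi>0$ is of class $C^d$ on $\mathbb T^d$, then no special flow under $\varphi$ over a translation of $\mathbb T^d$ is both mixing and of rank one.*

In particular $C^1$ cannot be replaced by $C^2$ in the theorem of [F2]. We do not determine the Hölder threshold between these two classes, and we do not know whether the map in Theorem 1.2 can be real analytic.

### 1.2. Twists and slow drifts.

Our examples are limits of integrable systems, as in the method of Anosov and Katok [AK]. A twist $(x,y)\mapsto(x+f(y),y)$ stretches short vertical segments along the horizontal circles. It is therefore nearly mixing for observables with small mean on each circle. This is the uniform stretch mechanism, see [F1].

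Now let $y$ drift by about $1/N$ at each step. The stretch still decorrelates two pieces of orbit, unless they start their turns around the $y$ circle at almost the same time. Mixing is thus reduced to spreading out the return times to a strip of width $1/N$. Slow drifts between integrable twists, and their study by stationary phase, appear in [OA, §2].

### 1.3. Spacers that depend on the phase.

After rescaling, the strip is a torus whose second coordinate is the *phase* $Ny$. We cut it into small cells that are permuted cyclically. Orbits through the $i$-th cell are delayed by an amount linear in $i$, and in the last cell the delay varies steeply. This combination of a staircase with stretch at the top of the tower comes from [F2].

The cells must be small in the phase, which a perturbation with bounded derivatives cannot see directly. The twist makes it visible: at a height where $f=l/m$, the variable $mx$ is a linear combination of the two coordinates of the strip. For flows we exploit this by stationary phase. For maps we insert shears at such heights, in the spirit of the plugins of Berger, Gourmelon and Helfter [BGH].

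### 1.4. Plan of the construction.

Section 2 contains definitions and criteria. Section 3 reduces Theorems 1.1 and 1.2 to one inductive step. Section 4 lists the properties required of the perturbation, and Sections 5 and 6 deduce rank one and mixing from them. The perturbation is constructed in Section 7 for flows and in Section 8 for maps. Section 9 proves Theorem 1.3 and is independent of Sections 3 to 8.

## 2. Preliminaries.

We write $e(t)=e^{2\pi it}$, $|A|$ for Lebesgue measure, $\|g\|$ for the supremum norm, and $\|t\|_{\mathbb T}$ for the distance to the integer lattice. Birkhoff sums are denoted $S_n$. Two fractions $l_1/m_1<l_2/m_2$ are *Farey neighbours* if $m_1l_2-m_2l_1=1$. Every open interval contains such a pair.

### 2.1. Special flows.

A *system* is a pair $X=(F,\varphi)$, where $F$ is an area preserving diffeomorphism of $\mathbb T^2$ homotopic to the identity and $\frac12<\varphi<2$. Its special flow is $T^t(z,s)=(z,s+t)$, acting on the quotient $M_X$ of $\mathbb T^2\times\mathbb R$ by $(z,s)\mapsto(Fz,s-\varphi(z))$. We identify $z$ with $(z,0)$. We treat two settings together.

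* **(A)** $F$ and $\varphi$ are entire, with the topology of locally uniform convergence on $\mathbb C^2$.
* **(B)** $F$ is $C^\infty$ and $\varphi=1$, with the $C^\infty$ topology.

Both spaces are completely metrizable, since a map homotopic to the identity with Jacobian one is a diffeomorphism.

### 2.2. The rank one property.

A tower of height $h$ is a disjoint union of levels $T^tB$, $0\le t<h$, with $t$ an integer in the case of a map. Rank one means the following. For each finite partition and each $\varepsilon>0$, there is a tower of measure greater than $1-\varepsilon$ in which all but a proportion $\varepsilon$ of the levels lie, up to a proportion $\varepsilon$, in a single atom.

**Definition 2.1.** An *$\varepsilon$-tower* of $X$ consists of a compact set $B\subset\mathbb T^2$ of diameter less than $\varepsilon$ and an integer $n_*$ such that:

* the sets $F^nB$, $0\le n<n_*$, are disjoint, and $n_*|B|>1-\varepsilon$;
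* all but fewer than $\varepsilon n_*$ of these indices are *good*, meaning that $\operatorname{diam}F^nB<\varepsilon$ and $\operatorname{osc}_BS_n\varphi<\varepsilon$.

Having an $\varepsilon$-tower is an open condition. The next statement is a variant of the criterion in [F2, §2.2].

**Proposition 2.2 (Criterion for rank one).** *If $X$ has $\varepsilon$-towers for all $\varepsilon>0$, then $F$ and the special flow have rank one.*

*Proof.* Fix $z_0\in B$, let $n_1$ be the last good index, and put $h=S_{n_1}\varphi(z_0)-\varepsilon$. The levels $T^tB$, $0\le t<h$, are disjoint. They cover everything above $F^nB$ for $n\le n_1-2$, so their relative measure is $1-O(\varepsilon)$. If $n$ is good and $S_n\varphi(z_0)\le t<S_{n+1}\varphi(z_0)$, then $T^tB$ has diameter $O(\varepsilon)$. These $t$ form a proportion $1-O(\varepsilon)$ of $[0,h)$.

Given a partition, choose compact subsets of its atoms that fill most of the space. Most levels lie mostly in their union, and a small level meets at most one of them. The same argument applies to $F$. ∎

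### 2.3. The mixing property.

In setting (A), an *observable* is a real function $a\in C_c(\mathbb T^2\times\mathbb R)$ with zero integral. In setting (B) it is a function $b(z)\kappa(s)$, where $b$ is continuous with zero mean and $\kappa$ is a fixed continuous function of integral one supported in $(0,1)$. Put $a^\flat=\int a\,ds$ and
$$a_X(z,s)=\sum_{n\in\mathbb Z}a\big(F^nz,\,s-S_n\varphi(z)\big),$$
$$C_X(a,t)=\int_{M_X}(a_X\circ T^t)\,a_X\,dz\,ds,\qquad p_X(a)=\inf_{n\ge1}\frac{\|S_na^\flat\|}n .$$
The function $a_X$ is bounded by a constant $M_a$ independent of $X$. The correlation $C_X(a,t)$ is continuous in $X$, uniformly for bounded $t$, and $p_X(a)$ is upper semicontinuous in $X$.

Fix observables $a_1,a_2,\dots$ such that every observable is a uniform limit of a subsequence with supports in a common compact set. By density we have two criteria.

* If $C_X(a_i,t)\to0$ as $t\to\infty$ for all $i$, then the flow is mixing in setting (A), and $F$ is mixing in setting (B).
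* If $p_X(a_i)=0$ for all $i$, then $F$ is uniquely ergodic, and hence so is the flow.

## 3. Integrable systems.

**Definition 3.1.** A system is *integrable* if
$$F=HF_0H^{-1},\qquad F_0(x,y)=(x+f(y),y),\qquad \varphi\circ H=\phi(y)+\psi\circ F_0-\psi,$$
where $H$ preserves area and the following holds.

* **(A)** $H^{\pm1}$, $\psi$ and $\phi$ are entire, $f$ is an irrational constant $\beta$, and $\phi$ has least period $1$.
* **(B)** $H$ is a $C^\infty$ diffeomorphism, $\psi=0$ and $\phi=1$. The function $f:\mathbb T\to\mathbb R$ is $C^\infty$, is analytic and nonconstant on $(0,1)$, and has all its derivatives equal to zero at $0$.

Examples are $\beta=\sqrt2$, $\phi=1+\frac14\cos2\pi y$ in (A), and $f=\mathsf b$ in (B), where
$$\mathsf b(y)=\exp(-1/\sin^2\pi y).$$

**Proposition 3.2.** *Let $X$ be integrable, let $\mathcal A$ be a finite set of observables, and let $\varepsilon>0$. There is $L$ such that every neighbourhood of $X$ contains an integrable system $X'$ that has an $\varepsilon$-tower and satisfies, for $a\in\mathcal A$,*
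$$p_{X'}(a)<\varepsilon,\qquad |C_{X'}(a,t)|\le C_a\,p_X(a)+\varepsilon\quad\text{for all }t\ge L .$$
*The constant $C_a$ depends only on $a$.*

*Proof of Theorems 1.1 and 1.2.* Start with any integrable $X_1$. Given $X_n$, let $L_n\ge n$ be provided by the proposition for $\mathcal A=\{a_1,\dots,a_{n+1}\}$ and $\varepsilon=1/(n+1)$.

Choose a closed neighbourhood $\mathcal U_n$ of $X_n$, of diameter less than $2^{-n}$ and contained in the interior of $\mathcal U_{n-1}$. We require that the tower and the bounds on $p$ obtained for $X_n$ persist on $\mathcal U_n$. We also require that $C(a_i,t)$ vary by less than $1/n$ on $\mathcal U_n$, for $i\le n$ and $0\le t\le L_n$. Then take $X_{n+1}$ in the interior of $\mathcal U_n$ as in the proposition.

The limit $X$ has $\varepsilon$-towers for all $\varepsilon$, and $p_X(a_i)=0$ for all $i$. For $n\ge3$, $i<n$ and $L_{n-1}\le t\le L_n$ we have
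$$|C_X(a_i,t)|\le \frac{C_{a_i}}{n-1}+\frac2n .$$
The criteria of Section 2 apply. ∎

The change of coordinates $(z,s)\mapsto(Hz,s-\psi(z))$ takes a system $(\tilde F,\tilde\varphi)$ near $(F_0,\phi)$ to the system
$$\big(H\tilde FH^{-1},\ (\tilde\varphi+\psi\circ\tilde F-\psi)\circ H^{-1}\big)$$
near $X$. It respects integrability, observables, their bounds $M_a$, correlations and $p$. It takes $\delta$-towers to $C\delta$-towers, with $C$ depending only on $X$. In proving Proposition 3.2 we may therefore assume that $X=(F_0,\phi)$.

## 4. The properties of the perturbation.

Fix $\delta\in(0,\frac18)$ and put $J=[0,1-\delta]$. We call $y$ the *height*. We lift maps to the cylinder $\mathbb T\times\mathbb R$, with deck transformation $D(x,y)=(x,y+1)$. On a second copy of the cylinder we use coordinates $\zeta=(\zeta_1,\zeta_2)$ and put $E\zeta=\zeta+(0,1)$. The constructions behind the next proposition are postponed to Sections 7 and 8.

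**Proposition 4.1.** *Let $\Lambda>0$ and $\eta\in(0,1)$, and let $\mathcal U$ be a neighbourhood of $X$. There exist an area preserving diffeomorphism $G$ of $\mathbb R^2$ commuting with integer translations, constants $q,r,\Gamma$, a compact set $B_0\subset\mathbb R^2$ and a set $\mathcal G\subset\mathbb T^2$ with the following property.*

*For infinitely many integers $N$ there are an integrable system $\tilde X=(\tilde F,\tilde\varphi)\in\mathcal U$, a number $\sigma=1/(N+O(1))<\eta$, a diffeomorphism $\Phi$ between the two cylinders, and functions $\Xi_j$ on $\mathbb T^2$, $j\ge0$, such that:*

**(P.1)** *$\tilde F$ increases the height by an amount between $(1-\eta)\sigma$ and $(1+\eta)\sigma$. For $-2\sigma\le y\le1-\delta$ it is given by $(x+\tilde f(y),y+\sigma)$, where $\|\tilde f-f\|_{C^1}<\eta$.*

**(P.2)** *$\Phi$ has Jacobian $1/\sigma$, and*
$$\Phi\tilde F=E\Phi,\qquad \Phi D^{-1}=E^{-N}G\Phi .$$
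*For $y\in J$ we have $\Phi(x,y)=(x-\Psi(y),y/\sigma)$, with $|\sigma\Psi'|\le\|f\|+1$.*

**(P.3)** *We have $|\Xi_j|\le\Gamma j$. If $n\ge0$, $z$ has height $y\in J$, and $\tilde F^nz$ has height $y'\in j+J$, then*
$$\Big|S_n\tilde\varphi(z)-\frac1\sigma\int_y^{y'}\phi-\Xi_j(\Phi z)\Big|<\eta .$$

**(P.4)** *We have $q\ge1/\delta$ and $q|B_0|>1-5\delta$. For $0\le i<q$, the sets $G^iB_0$ have diameter less than $\delta$ in $\mathbb R^2$ and disjoint projections to $\mathbb T^2$, and $\operatorname{osc}_{B_0}\Xi_i<\delta$.*

**(P.5)** *We have $|\mathcal G|\ge1-4\delta$. For every $c\in\mathbb R$, the measure of $\{\zeta\in\mathcal G:|\Xi_j(\zeta)-c|\le\Lambda\}$ is at most $2\delta$ if $j\ge1$, and at most $\delta/j$ if $j\ge r$.*

Thus $G$ is the rescaled return map, and $\Xi_j$ is the delay accumulated in $j$ turns.

To prove Proposition 3.2 we first take $\delta$ small in terms of $X$, $\mathcal A$ and $\varepsilon$. We then take $L$ from Lemma 6.2 below and put $\Lambda=L+3$. Next we take $\eta<\delta$ and $\mathcal U$ small, and finally $N$ large.

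The bound on $p_{\tilde X}(a)$ follows from (P.1). Put $b=a^\flat$, $\bar b(y)=\int b(x,y)\,dx$, and
$$b_m(y)=\max_x\Big|\frac1mS^{F_0}_mb(x,y)-\bar b(y)\Big| .$$
Since $f(y)$ is irrational for almost every $y$, we can fix $m$ with $\int b_m<\varepsilon/2$. For small $\mathcal U$, averages of $b$ over $m$ steps of $\tilde F$ are close to those of $F_0$. For small $\eta$, long averages of $\bar b$ and $b_m$ along any orbit of $\tilde F$ are close to their integrals, by (P.1). As $\int\bar b=0$, we get $p_{\tilde X}(a)<\varepsilon$.

## 5. Proof of the rank one property.

Translate $B_0$ by an integer vector so that $0\le\zeta_2\le2$ on it. Put $B=\Phi^{-1}B_0$ and $n_*=(q-1)N$. For large $N$, (P.4) gives
$$n_*|B|=(q-1)N\sigma|B_0|>1-7\delta .$$

Suppose that $\tilde F^nz=\tilde F^{n'}z'$ on the torus, with $z,z'\in B$ and $0\le n,n'<n_*$. By (P.2), the corresponding points of $B_0$ satisfy $E^n\zeta=E^{n'-jN}G^j\zeta'$ for some $j$. Since $G-\mathrm{id}$ is bounded independently of $N$, we have $|j|<q$ for large $N$. Then (P.4) gives $j=0$, $\zeta=\zeta'$ and $n=n'$. So the levels are disjoint.

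Let $n=iN+n'$, with $0\le i\le q-2$ and $C'\le n'\le(1-\delta)N-C'$. If $C'$ is a large constant independent of $N$, the set
$$D^{-i}\tilde F^nB=\Phi^{-1}(E^{n'}G^iB_0)$$
has its heights in $J$. There $\Phi^{-1}$ has Lipschitz constant at most $\|f\|+3$, so $\tilde F^nB$ has diameter $O(\delta)$, as does $B$. The heights $y$ and $y'$ in (P.3) each vary by at most $\sigma\delta$ over $B$. Hence $\operatorname{osc}_BS_n\tilde\varphi\le4\delta+\delta+2\eta$.

For large $N$ these indices form a proportion at least $1-2\delta$. We have found a $C\delta$-tower, with $C$ depending only on $X$. ∎

## 6. Proof of mixing.

Let $\Sigma=\{0\le y<\sigma\}$. By (P.1), each orbit meets $\Sigma$ exactly once per turn. For $z\in\Sigma$, let $R_j(z)$ be the flow time of the $j$-th return, with $R_0=0$. The *regular arc* of $z$ is its flow orbit up to the last iterate before the height leaves $J$.

### 6.1. Step 1. Two regular arcs.

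Put $\bar\phi=\int_0^1\phi$, and let $Y$ be the inverse of $y\mapsto\int_0^y\phi$. Let $\mathcal K=\mathbb Z^2\setminus\{0\}$ in setting (A), and $\mathcal K=\{k\in\mathbb Z^2:k_1\ne0\}$ in setting (B). For $k\in\mathcal K$ put
$$\nu_k=\frac{k_1f+k_2}{\phi}\circ Y .$$

**Lemma 6.1.** *Let $k,k'\in\mathcal K$ and $|\varsigma|<\bar\phi$. Then $\nu_k'\ne0$ almost everywhere on $(0,\bar\phi)$. Unless $k=k'$ and $\varsigma=0$, we have $\nu_k(v+\varsigma)\ne\nu_{k'}(v)$ for almost every $v$ such that $v$ and $v+\varsigma$ lie in $(0,\bar\phi)$.*

*Proof.* These functions are analytic and nonconstant on $(0,\bar\phi)$. It suffices to rule out the identity $\nu_k(v+\varsigma)\equiv\nu_{k'}(v)$.

In setting (A), $\nu_k=(k_1\beta+k_2)Y'$, so the identity holds on $\mathbb R$. Taking means gives $k=k'$. Then $Y(v+\varsigma)-Y(v)$ is a constant in $(-1,1)$, and it is a period of $\phi$. Hence $\varsigma=0$.

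In setting (B), $\nu_k=k_1f+k_2$. If $\varsigma>0$, letting $v\to0$ shows that all derivatives of $f$ vanish at $\varsigma\in(0,1)$, which is impossible. The case $\varsigma<0$ is symmetric. If $\varsigma=0$, then $k=k'$ because $f$ is not constant. ∎

**Lemma 6.2.** *Given $a$ and $\delta$, there are $L$, $\eta$ and $\mathcal U$ with the following property. Let $\tilde X\in\mathcal U$ satisfy (P.1), and (P.3) for $j=0$, with $\sigma<\eta$. Let $z,z'\in\Sigma$ and $|\Delta|\ge L$. Let $I$ be an interval on which $T^\tau z$ and $T^{\tau+\Delta}z'$ run along the regular arcs of $z$ and $z'$. Then*
$$\sigma\Big|\int_Ia_{\tilde X}(T^{\tau+\Delta}z')\,a_{\tilde X}(T^\tau z)\,d\tau\Big|\le C'_a\,p_X(a)+\delta ,$$
*where $C'_a$ depends only on $a$.*

*Proof.* It suffices to show that the upper limit of the left side is at most $C_a'p_X(a)$ along any sequence with $\tilde X\to X$, $\eta\to0$ and $|\Delta|\to\infty$.

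We can write $a_X=\mathbf a(y,\theta)$, where $\mathbf a$ is continuous on $\mathbb T\times\mathbb T^2$ and
$$\theta=\big(x+f(y)s/\phi(y),\ s/\phi(y)\big).$$
Let $\mathbf a_0$ be the mean of $\mathbf a$ over $\theta$ in setting (A), and over $\theta_1$ in setting (B). The horizontal circles are invariant under $F_0$, so $|\int a^\flat\,dx|\le p_X(a)$ at every height. Hence $\|\mathbf a_0\|\le\max(2,\|\kappa\|)\,p_X(a)$. The terms involving $\mathbf a_0$ therefore contribute at most $C_a'p_X(a)$. The function $\mathbf a-\mathbf a_0$ is a uniform limit of finite sums of functions $\alpha(y)e(k\cdot\theta)$, with $k\in\mathcal K$ and $\alpha$ continuous.

Let $(x_n,y_n)$ be the iterates of $z$ along its regular arc, and put $\tau_n=\sigma^{-1}\int_0^{y_n}\phi$. Let $\theta(\tau)$ be the curve that is affine on each $[\tau_n,\tau_{n+1}]$ and goes from $(x_n,n)$ to $(x_n+\tilde f(y_n),n+1)$. By (P.3), uniformly along the arc,
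$$a_{\tilde X}(T^{\tau-\tau_0}z)=\mathbf a\big(Y(\sigma\tau),\theta(\tau)\big)+o(1),\qquad k\cdot\dot\theta(\tau)=\tilde\nu_k(\sigma\tau)+O(\sigma).$$
Here $\tilde\nu_k$ is defined with $\tilde f$ in place of $f$, and it tends to $\nu_k$ in $C^1$. Define $\hat\theta$ in the same way for $z'$. The shifts $\tau_0$ are bounded, so we absorb them in $I$ and $\Delta$.

Put $v=\sigma\tau$. Along a subsequence, $\sigma\Delta\to\varsigma$ with $|\varsigma|<\bar\phi$, and $\sigma I$ converges to an interval. It remains to show that $e(\Theta)\to0$ weakly in the interior of this interval, where
$$\Theta(v)=k\cdot\hat\theta(v/\sigma+\Delta)-k'\cdot\theta(v/\sigma),\qquad k,k'\in\mathcal K .$$
We have
$$\Theta'(v)=\sigma^{-1}\big(\tilde\nu_k(v+\sigma\Delta)-\tilde\nu_{k'}(v)\big)+O(1)=\lambda\,\big(g(v)+o(1)\big)$$
with the following choices. If $k=k'$ and $\varsigma=0$, take $\lambda=\Delta$ and $g=\nu_k'$. Otherwise take $\lambda=1/\sigma$ and $g(v)=\nu_k(v+\varsigma)-\nu_{k'}(v)$.

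The integral of $e(\Theta)\Theta'/\lambda$ over any subinterval is $O(1/|\lambda|)$, and $|\lambda|\to\infty$. So the product of $g$ with any weak limit of $e(\Theta)$ is zero. By Lemma 6.1, $g\ne0$ almost everywhere, and the weak limit vanishes. ∎

### 6.2. Step 2. The return times are spread out.

The map $\Phi$ identifies $\Sigma$, with its normalized area, with $\mathbb T\times[0,1)$. By (P.3),
$$|R_j-j\bar\phi/\sigma-\Xi_j\circ\Phi|\le3 .$$
Fix $t$. If $j\ge1$ and $|R_j(z)-t|\le L$ for some $z$, then $|j\bar\phi/\sigma-t|\le\Gamma j+\Lambda$. Once $N$ is large, independently of $t$, all such $j$ lie in an interval $[j_0,2j_0]$, and at most one of them is less than $r$. By (P.5), the set
$$\Sigma_t=\{z\in\Sigma:\ |R_j(z)-t|\le L\text{ for some }j\ge1\}$$
has relative measure at most
$$4\delta+2\delta+\sum_{j=j_0}^{2j_0}\frac\delta j\le8\delta .$$

### 6.3. Step 3. Combining the two estimates.

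We have $|\Sigma|=\sigma$ and
$$C_{\tilde X}(a,t)=\int_\Sigma\int_0^{R_1(z)}a_{\tilde X}(T^{t+\tau}z)\,a_{\tilde X}(T^\tau z)\,d\tau\,dz .$$
Each turn lasts $\bar\phi/\sigma+O(1)$. For large $N$, all but $3\delta/\sigma$ of this time is spent on the regular arc.

Let $t\ge L$ and $z\notin\Sigma_t$. The interval $[t,t+R_1(z)]$ meets at most three turns. After removing a set of $\tau$ of measure $O(\delta/\sigma)$, the inner integral splits into at most three integrals of the kind in Lemma 6.2. Their offsets are $\Delta=t-R_j(z)$, so $|\Delta|\ge L$. With Step 2 this gives
$$|C_{\tilde X}(a,t)|\le3C_a'\,p_X(a)+O\big((1+M_a^2)\delta\big)\qquad(t\ge L).$$
This completes the deduction of Proposition 3.2 from Proposition 4.1. ∎

## 7. Construction of the analytic perturbation.

### 7.1. The drift.

This subsection serves both settings. Suppose we are given a smooth periodic function $f_1$, a vector $\gamma\in\mathbb R^2$, and a smooth function $\chi$ with $\chi(0)=0$ and $\chi(y+1)=\chi(y)+1$. Put
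$$\frac1\sigma=N-\gamma_2,\qquad\Psi(y)=\frac1\sigma\int_0^yf_1+c\,\chi(y),$$
where $c\in[0,1)$ is chosen so that $\Psi(1)=\gamma_1$ modulo $1$. Define
$$\tilde f(y)=\Psi(y+\sigma)-\Psi(y),\qquad F_1(x,y)=(x+\tilde f(y),y+\sigma),\qquad\Phi_0(x,y)=(x-\Psi(y),y/\sigma).$$
Then $\tilde f$ is periodic, and $\tilde f=f_1+O(\sigma)$ in every $C^k$ norm. If $f_1$ and $\chi$ are entire, this also holds locally uniformly on $\mathbb C$. Writing $\mathrm{Tr}_\gamma$ for the translation by $\gamma$, we have
$$\Phi_0F_1=E\Phi_0,\qquad\Phi_0D^{-1}=E^{-N}\mathrm{Tr}_\gamma\Phi_0. \tag{7.1}$$

Given Farey neighbours $l_1/m_1<l_2/m_2$, we use the unimodular coordinates
$$u=m_1\zeta_1+l_1\zeta_2,\qquad w=m_2\zeta_1+l_2\zeta_2 .$$
In these coordinates $\zeta_2=m_1w-m_2u$. The map $E$ is the translation by $(l_1,l_2)$, and $E_1\zeta=\zeta+(1,0)$ is the translation by $(m_1,m_2)$.

For the rest of this section we are in setting (A). Take $\chi(y)=y$ and $f_1(y)=\beta+\lambda\sin2\pi y$, with $\lambda>0$ small in terms of $\eta$ and $\mathcal U$. Put $Z=(1-\delta,1)$, so that $f_1'>0$ on $Z$. Choose the Farey neighbours in $f_1(Z)$.

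### 7.2. The spacer function.

Take $K>1/\delta$ and put $q=r=K(K+1)$. In the coordinates $(u,w)$, let $G_0$ be the translation by $(\frac1{K+1},\frac1K)$. The cells
$$Q_i=G_0^i\big([0,\tfrac1{K+1}]\times[0,\tfrac1K]\big),\qquad0\le i<r,$$
tile $\mathbb T^2$. We take $K$ so large that their diameter in the coordinates $\zeta$ is less than $\delta$. Let $Q_i^*$ be $Q_i$ shrunk about its centre by the factor $1-2\delta$. These cores lie in $\Omega=\{\|Kw\|_{\mathbb T}\ge\delta\}$, which is a union of $K$ annuli.

Put $A_1=2\Lambda+3$ and $A_2=1+8\Lambda rK/\delta$. Choose a smooth function $\xi^*$ on $\Omega$ such that:

(a) $\xi^*=A_1i$ on a neighbourhood of $Q_i^*$, for $i\le r-2$;

(b) $\partial_w\xi^*\ge0$ on $\Omega$, and $\partial_w\xi^*\ge A_2$ on a neighbourhood of $Q_{r-1}\cap\Omega$.

To obtain it, take on each annulus a function of $u$ alone satisfying (a). On the annulus of $Q_{r-1}$, add $A_2w$ times a nonnegative cutoff function of $u$.

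Let $G=\mathrm{Tr}_\gamma$ be the translation by $(\vartheta,1/K)$ in the coordinates $(u,w)$, where $\vartheta$ is a quadratic irrational. It preserves $\Omega$. We take $\vartheta$ so close to $1/(K+1)$ that:

* the sets $G^iQ_0^*$, $0\le i<r$, are disjoint;
* for $0\le j\le r$, the set $G^jQ_i^*$ lies in the neighbourhood attached in (a) or (b) to the index $i+j$ modulo $r$;
* any $r$ consecutive iterates of a point of $\Omega$ meet the neighbourhood in (b).

Approximate $\xi^*$ in $C^1(\Omega)$ by a real trigonometric polynomial, written as the real part of a sum of terms $e(pu+p'w)$ with $p\ge0$. By Runge's theorem, $1/z$ is a uniform limit of polynomials on a neighbourhood of any proper closed arc of the unit circle. Since $\Omega$ avoids $w=0$, we may replace $e(-w)$ by a polynomial in $e(w)$. We obtain a constant $c_0$ and a finite sum $\xi$ with
$$\xi=\operatorname{Re}\sum_{p,p'\ge0,\ p+p'>0}c_{p,p'}\,e(pu+p'w),\qquad\|\xi+c_0-\xi^*\|_{C^1(\Omega)}<\frac\delta{4r}, \tag{7.2}$$
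the derivatives being taken in $(u,w)$. Every character in this sum has the form $e(m\zeta_1+l\zeta_2)$ with $m\ge1$ and $l/m\in f_1(Z)$.

### 7.3. Reading the phase.

**Lemma 7.1.** *As $N\to\infty$, there are real entire periodic functions $\rho_N$ tending to $0$ locally uniformly on $\mathbb C^2$, and smooth functions $\xi_N\to\xi$ in $C^1(\mathbb T^2)$, with the following property. If $n\ge0$, $z$ has height in $J$ and $F_1^nz$ has height in $j+J$, then*
$$S_n^{F_1}\rho_N(z)=S_j^G\xi_N(\Phi_0z)+O(\sqrt\sigma),$$
*uniformly in $z$, $n$ and $j$.*

*Proof.* By linearity it is enough to treat one character $e(m\zeta_1+l\zeta_2)$, with complex valued functions. Let $y_*\in Z$ solve $mf_1(y_*)=l$, and put
$$g(y)=\frac{e(mf_1(y))-1}{e(y-y_*)-1},\qquad\rho(x,y)=e(mx)g(y).$$
The function $g$ is entire and periodic, and $g(y_*)=mf_1'(y_*)\ne0$.

At heights in $J$ we have $\rho=V\circ F_1-V+O(\sigma)$, where $V=e(mx)/(e(y-y_*)-1)$ is bounded. Hence the sum of $\rho$ over any orbit segment with heights in $J$ is $O(1)$.

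Choose a smooth function $\varpi$, supported in $[0,\frac32]$ and equal to $1$ on $[\frac12,1]$, with $\sum_i\varpi(y-i)=1$. Put
$$\Pi(\zeta)=\sum_{n\in\mathbb Z}(\varpi\rho)(\Phi_0^{-1}E^n\zeta).$$
By (7.1), $S_j^G\Pi(\Phi_0z)$ is the sum of $\rho$ along the whole lifted orbit of $z$, with weight $\sum_{0\le i<j}\varpi(y-i)$. This weight differs from the indicator function of the orbit segment only at heights in $J$ and $j+J$. Summation by parts gives
$$S_n\rho(z)=S_j^G\Pi(\Phi_0z)+O(1).$$

Poisson summation gives
$$\Pi(\zeta)=\frac{e(m\zeta_1)}\sigma\sum_{l'\in\mathbb Z}I_{l'}\,e(l'\zeta_2),\qquad I_{l'}=\int\varpi(y)g(y)\,e\big(m\Psi(y)-l'y/\sigma\big)\,dy .$$
Treat the factor $e(mcy)$ as part of the amplitude. The remaining phase has derivative $(mf_1-l')/\sigma$.

For $l'\ne l$, the quotient $g/(mf_1-l')$ is smooth, so one integration by parts gives $I_{l'}=O(\sigma)$. For large $|l'|$, three integrations give $I_{l'}=O(\sigma^3|l'|^{-3})$. Thus
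$$\sum_{l'\ne l}(1+|l'|)\,|I_{l'}|=O(\sigma).$$

For $l'=l$, the same quotient is smooth on the support of $\varpi$ except at $y_*$, which is a nondegenerate critical point. Stationary phase gives
$$|I_l|\sim|g(y_*)|\sqrt{\frac\sigma{mf_1'(y_*)}} .$$
So $\sigma/I_l=O(\sqrt\sigma)$, and we take $\rho_N=\sigma\rho/I_l$ and $\xi_N=\sigma\Pi/I_l$. ∎

### 7.4. Checking the properties of Proposition 4.1.

Let $N$ be a large multiple of $m_2$. Put
$$\tilde F=F_1,\qquad\Phi=\Phi_0,\qquad\tilde\varphi(x,y)=\frac1\sigma\int_y^{y+\sigma}\phi+\rho_N(x,y),\qquad\Xi_j=S_j^G\xi_N .$$
Then $\tilde X\in\mathcal U$. Properties (P.1) to (P.3) follow from (7.1) and Lemma 7.1, with $\Gamma=\|\xi\|+1$. The inequality in (7.2) holds for $\xi_N$ as well. So (a) gives (P.4) with $B_0=Q_0^*$.

*Proof of (P.5).* Let $\mathcal G=\bigcup Q_i^*$ and $j\ge1$. On a core $Q_i^*$ with $i+j<r$, the function $\Xi_j$ is within $1$ of $A_1ij$ plus a constant depending only on $j$. So at most one such core meets $\{|\Xi_j-c|\le\Lambda\}$. It contributes at most $1/r\le\delta$, and only when $j<r$.

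On the other cores, the first $j$ iterates visit the neighbourhood in (b) at least $\max(1,\lfloor j/r\rfloor)\ge j/(2r)$ times. Hence
$$\partial_w\Xi_j\ge\frac{A_2j}{4r}. \tag{7.3}$$
Each circle $u=\mathrm{const}$ meets at most $K$ cores. These cores therefore contribute at most $8\Lambda rK/(A_2j)\le\delta/j$.

*Proof of integrability.* By (7.1), $\Phi_0$ conjugates $\tilde F$ to the translation $E$ on $\mathbb R^2/\mathcal L$, where the lattice $\mathcal L$ is generated by the translations $E_1$ and $E^{-N}G$. The linear form $Kw$ takes the values $Km_2$ and $1-KNl_2$ on these generators. They are coprime because $m_2$ divides $N$.

So $y^+=Kw$ is a primitive character of $\mathbb R^2/\mathcal L$, and it is invariant under $E$. Complete it to a basis $(x^+,y^+)$ of the characters. This change of coordinates is entire, has an entire inverse and preserves area, and in it
$$\tilde F(x^+,y^+)=(x^++\beta^+,y^+).$$
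The number $\beta^+$ belongs to $\mathbb Q(\vartheta)$. It is irrational because $G$ is not periodic on $\mathbb T^2$. Hence it is Diophantine, and Fourier series give $\tilde\varphi=\phi^+(y^+)+\psi^+\circ\tilde F-\psi^+$ with $\phi^+$ and $\psi^+$ entire.

By (P.3), $\phi^+=\bar\phi+\sigma\lim_j\Xi_j/j$. Inequality (7.3) holds on all of $\Omega$ for $j\ge r$, so $\phi^+$ is strictly increasing on $[\delta,1-\delta]$. It therefore has no period in $(0,\frac12]$, and its least period is $1$. ∎

## 8. Construction of the smooth perturbation.

We are now in setting (B). Since $f$ is flat at $0$, it is a $C^\infty$ limit of functions that are constant near $0$. Take Farey neighbours very close to $f(0)$ and add small bump functions. This gives a function $f_1$, as close to $f$ as we wish, and five disjoint closed intervals $Z_1<\dots<Z_5$ in $(1-\delta,1)$ such that
$$f_1=l_1/m_1\ \text{ on }Z_1,Z_3,Z_5,\qquad f_1=l_2/m_2\ \text{ on }Z_2,Z_4 .$$
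In Section 7.1 we take $\chi$ to be constant on each $Z_i$.

### 8.1. The map $G$.

Let $K>1/\delta$, $r=K^2$ and $q=r-K$. Put
$$I_i=\Big[\frac{i+\delta}r,\frac{i+1-\delta}r\Big],\qquad W_p=\Big[\frac{p+\delta}K,\frac{p+1-\delta}K\Big],\qquad W=\bigcup_{0\le p<K}W_p .$$
Choose smooth periodic functions with $\alpha_1=p/r$ on $W_p$ for $0\le p<K$, and $\alpha_2=-i/K$ on $I_i$ for $0\le i<r$. Let $h$ be the shear $(u,w)\mapsto(u+\alpha_1(w),w)$ followed by the shear $(u,w)\mapsto(u,w+\alpha_2(u))$. This is a smoothed block-slide map, as in [BK].

For $i<q$, it maps $I_i\times W_p$ by the translation $(p/r,-(i+p)/K)$. So $h(I_i\times W)$ lies in a square of side $1/K$ in the plane. We fix $K$ so large that such squares have diameter less than $\delta/2$ in the coordinates $\zeta$.

Let $A_1$ be a large integer and $A_2$ a large number. Let $\alpha_3$ be smooth, periodic and equal to $A_1i^2$ on $I_i$ for $0\le i<r$. Let $\alpha_4$ be the periodic function equal to $A_2\mathsf b(ru)$ on $[1-\frac1r,1]$ and to $0$ on the rest of $[0,1]$. Define
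$$g(u)=\alpha_3(u+\tfrac1r)-\alpha_3(u)+\alpha_4(u),\qquad G_1(u,w)=(u+\tfrac1r,\ w+g(u)),\qquad G=hG_1h^{-1}.$$

Each shear is a translation composed with a shear of mean zero, and translations normalize shears. So we can write
$$G=\mathrm{Tr}_\gamma\,\mathsf S_5^{-1}\cdots \mathsf S_1^{-1}.$$
Here $\mathsf S_1,\mathsf S_3,\mathsf S_5$ add to $w$ a periodic function of $u$ of mean zero, and $\mathsf S_2,\mathsf S_4$ add to $u$ a periodic function of $w$ of mean zero. We apply Section 7.1 with this $\gamma$.

### 8.2. Inserting the shears.

For odd $i$, the map $\Phi_0^{-1}\mathsf S_i\Phi_0$ is the time $\sigma$ map of a Hamiltonian $g_i(u\circ\Phi_0)$. The function $g_i$ does not depend on $N$, and it is periodic because the shear has mean zero. At heights in $Z_i$ we have $\sigma\Psi'=l_1/m_1$, so there
$$u\circ\Phi_0=m_1x+\mathrm{const}.$$
For even $i$ the same holds with $w$ and $m_2$ in place of $u$ and $m_1$.

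Multiply the $i$-th Hamiltonian by a fixed smooth function of $y$ that is $0$ below the middle third of $Z_i$ and $1$ above it. Let $P_i$ be the time $\sigma$ map of the product. It has the following properties for large $N$.

* It changes heights by $O(\sigma)$.
* It is the identity below the middle half of $Z_i$, and it equals $\Phi_0^{-1}\mathsf S_i\Phi_0$ above it.
* On a neighbourhood of the middle half it is $\mathrm{id}+O(\sigma)$ in every $C^k$ norm, and it commutes with the horizontal rotation by the value of $f_1$ on $Z_i$.

On a neighbourhood of the strip $0\le y\le1$ put
$$\Phi=\Phi_0P_1\cdots P_5,\qquad\tilde F=\Phi^{-1}E\Phi .$$
Each $\mathsf S_i$ commutes with $E$. Hence $\tilde F=P_i^{-1}F_1P_i$ near the middle half of $Z_i$, and $\tilde F=F_1$ elsewhere. Near the middle half of $Z_i$, the map $F_1$ is that horizontal rotation composed with the vertical translation by $\sigma$. So $\tilde F=F_1+O(\sigma^2)$ in every $C^k$ norm. Thus $\tilde F$ defines an area preserving diffeomorphism of $\mathbb T^2$, the system $\tilde X=(\tilde F,1)$ lies in $\mathcal U$, and (P.1) holds.

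We have $\Phi=\Phi_0$ near $y=0$, and $\Phi=\mathsf S_1\cdots \mathsf S_5\Phi_0$ near $y=1$. By (7.1), $\Phi D^{-1}=E^{-N}G\Phi$ near $y=1$. This relation extends $\Phi$ to a diffeomorphism of the whole cylinder, and (P.2) follows.

### 8.3. Checking the properties of Proposition 4.1.

In the situation of (P.3), property (P.2) gives $(y'-j)/\sigma=n-jN+\zeta_2(G^j\Phi z)$. So (P.3) holds without error for
$$\Xi_j=j\gamma_2-(\zeta_2\circ G^j-\zeta_2).$$

Take $B_0=h(I_0\times W)$. For $i<q$ the set $G_1^i(I_0\times W)$ is an integer translate of $I_i\times W$. So $G^iB_0$ is an integer translate of $h(I_i\times W)$, and (P.4) follows.

*Proof of (P.5).* Let $C_h=\|\zeta_2\circ h-\zeta_2\|$, which does not depend on $A_1$ or $A_2$. The function $\Xi_j\circ h$ is within $2C_h$ of $-m_1S_jg(u)$ plus a constant, the sums being taken over the rotation by $1/r$. It therefore suffices to bound the sets where $S_jg$ lies within $\Lambda'=\Lambda+2C_h$ of a given number.

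Let $\mathcal G$ be the image under $h$ of $\{\|2ru\|_{\mathbb T}\ge2\delta\}$, a set of measure $1-4\delta$. On this set $u$ belongs to some $I_i$, and $|\mathsf b'(ru)|\ge c_\delta>0$.

If $i+j<r$, then $S_jg=A_1(2ij+j^2)$ on $I_i$. For $A_1>\Lambda'$, at most one such $i$ contributes. It contributes at most $1/r\le\delta$, and only when $j<r$.

Otherwise $S_jg=\mathrm{const}+\nu A_2\mathsf b(ru)$ on $I_i$, where $\nu\ge j/(2r)$ counts the visits to the last interval. As $\mathsf b$ has two monotone branches, these $i$ contribute in total at most $8\Lambda'r/(A_2c_\delta j)$. This is at most $\delta/j$ for large $A_2$.

*Proof of integrability.* Let $N$ be a large multiple of $m_1$. The map $h^{-1}\Phi$ conjugates $\tilde F$ to $E$, acting on the quotient of $\mathbb R^2$ by the commuting maps $E_1$ and $E^{-N}G_1$. These translate $u$ by $m_1$ and by $\frac1r-Nl_1$, and the two numbers generate $\frac1r\mathbb Z$. So $ru$ modulo $1$ is an invariant submersion with connected fibres.

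The fibres are the orbits of the vector field $\partial_w$, which commutes with all these maps. The stabilizer of a line $u=\mathrm{const}$ is generated by $E_1^{\,rNl_1-1}(E^{-N}G_1)^{rm_1}$. Since $S_rg=A_2\mathsf b(ru)$, the period of the fibre is
$$P(u)=rN+m_2-m_1A_2\mathsf b(ru)>0 .$$
Choose a smooth closed section $w=w_0(u)$ of this circle bundle and put
$$x^+=\frac{w-w_0(u)}{P(u)},\qquad y^+=\int_0^uP\Big/\int_0^{1/r}P .$$
These are area preserving coordinates on the torus, and in them $\tilde F=(x^++f^+(y^+),y^+)$.

The map $E^{m_1}E_1^{-l_1}$ is the translation by $(0,1)$ in the coordinates $(u,w)$. Hence $f^+=1/(m_1P)+\mathrm{const}$. This function of $y^+$ is smooth, analytic and nonconstant on $(0,1)$, and flat at $0$. ∎

This proves Proposition 4.1, and with it Theorems 1.1 and 1.2.

## 9. Special flows over translations.

We prove Theorem 1.3. The idea is that nearby orbits separate polynomially along the flow, as in Ratner's work [Ra], and that a rank one tower does not allow this. We use the Remez inequality: if $P$ is a polynomial of degree at most $d$, $I$ is an interval and $A\subset I$ has positive measure, then
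$$\sup_I|P|\le(4|I|/|A|)^d\sup_A|P| .$$

Let $R$ be the translation by $\omega$. Suppose that the special flow on $(M,\mu)$ is mixing and of rank one. Then $R$ is minimal, so the flow has no periodic orbit. Put $\varphi_-=\min\varphi$ and $\varphi_+=\max\varphi$.

### 9.1. Typical points.

Apply rank one to partitions with mesh tending to zero. We get towers of measure tending to $1$, of height $h$ and with level function $\ell$, and measurable maps $c:[0,h)\to M$ such that
$$\operatorname{dist}\big(p,c(\ell(p))\big)\to0\quad\text{in measure.}$$
We have $h\to\infty$, since otherwise $\mu$ would be carried by an orbit segment. All limits below are taken along this sequence.

Fix a small $\kappa>0$, and let $\epsilon_h\to0$ slowly. Call $z\in\mathbb T^d$ *typical* if $z$ is in the tower with $2\kappa h\le\ell(z)\le(1-2\kappa)h$, and the function $e_z(t)=\operatorname{dist}(T^tz,c(\ell(z)+t))$ satisfies
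$$\frac1h\int_{-2\kappa h}^{2\kappa h}e_z\le\epsilon_h,\qquad\int_{-1/\epsilon_h}^{1/\epsilon_h}e_z\le\epsilon_h .$$
By Fubini's theorem and Markov's inequality, the typical points have measure greater than $3/4$. Put $n_h=\lfloor\kappa h/\varphi_+\rfloor$.

**Lemma 9.1.** *Let $z$ be typical and let $z'-z\to0$. Assume that $z'$ is typical, or that $z'=R^Qz$ with $0\le Q\le n_h$. Assume also that $|S_n\varphi(z')-S_n\varphi(z)|\le1$ for at least half of the $n\in[0,n_h)$. Then $k=\ell(z')-\ell(z)$ is bounded. If $z'$ is typical, then $\operatorname{dist}(T^tz,T^tz')\to0$ in relative measure on $[0,\kappa h]$.*

*Proof.* The set $\mathcal D=\{(p,T^sp):p\in M,\ |s|\le1\}$ is compact and null for $\mu\times\mu$. By hypothesis, $(T^tz,T^tz')$ is within $o(1)$ of $\mathcal D$ for a set of $t\in[0,\kappa h]$ of measure at least a fixed multiple of $h$. By typicality, the same is true of $(c(\ell(z)+t),c(\ell(z)+k+t))$.

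Integrating over the corresponding levels, we find a set of points $p$, of measure bounded below, for which $(p,T^kp)$ is within $o(1)$ of $\mathcal D$. If $|k|\to\infty$ along a subsequence, this contradicts mixing. So $k$ is bounded.

If $z'$ is typical, it follows that $T^tz'$ is within $o(1)$ of $T^{t+k}z$ for most $t\in[0,\kappa h]$, and also for most $t\in[0,1]$. On $[0,1]$ it is also within $o(1)$ of $T^tz$. As there is no periodic orbit, $k\to0$. ∎

### 9.2. The critical scale.

By Dirichlet's theorem there is $Q$ with $1\le Q\le n_h$ such that $Q\omega$ is congruent to a vector $v=O(h^{-1/d})$. Necessarily $Q\to\infty$. Since $\varphi$ is $C^d$ and $h|v|^d=O(1)$, Taylor's formula gives:

$(*)$ *Uniformly in $z$ and in $j=O(h)$, the function $\theta\mapsto S_j\varphi(z+\theta v)$ is within $o(1)$ on $[0,1]$ of a polynomial of degree at most $d$.*

Apply the maximal ergodic inequality to the flow $z\mapsto z+\theta v$. It gives a typical point $z$ such that, for every $\theta_*\in(0,1]$, the point $z+\theta v$ is typical for at least half of the $\theta\in[0,\theta_*]$. Put
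$$M_n(\theta_*)=\max_{0\le\theta\le\theta_*}|S_n\varphi(z+\theta v)-S_n\varphi(z)|,\qquad\mathcal E(\theta_*)=\frac1{n_h}\sum_{n<n_h}\min\big(1,M_n(\theta_*)\big).$$
The function $\mathcal E$ is continuous, and $\mathcal E(0)=0$. If $\mathcal E(\theta_*)\le\frac12$, then $M_n(\theta_*)\le1$ for at least half of the $n$.

If $\mathcal E(1)\le\frac12$ along a subsequence, Lemma 9.1 applies to $z'=R^Qz$. This is impossible, because then $k=S_Q\varphi(z)\to\infty$. So for large $h$ we can choose $\theta_*$ with $\mathcal E(\theta_*)=\frac12$.

### 9.3. End of the proof.

Lemma 9.1 now applies to all typical points $z+\theta v$ with $\theta\le\theta_*$. It does so uniformly, since it holds for every choice of a sequence of such points. By Fubini's theorem, for all but $o(h)$ indices $n<n_h$ there is a time
$$t\in S_n\varphi(z)+\big[\tfrac13\varphi_-,\tfrac23\varphi_-\big]$$
at which $T^t(z+\theta v)$ is within $o(1)$ of $T^tz$ for a set of $\theta\in[0,\theta_*]$ of measure at least $\theta_*/3$.

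Fix such an $n$, and put $u_j(\theta)=S_j\varphi(z+\theta v)-S_n\varphi(z)$. For each of these $\theta$ there is $j=O(h)$ with
$$\|(j-n)\omega\|_{\mathbb T}\le\epsilon,\qquad|u_j(\theta)|\le\epsilon, \tag{9.1}$$
where $\epsilon=o(1)$ does not depend on $n$ or $\theta$.

The integers $j$ satisfying the first inequality are separated by gaps of at least $m$, where $m\to\infty$. For these $j$ the sets
$$O_j=\{\theta\in[0,\theta_*]:\ |u_j(\theta)|<m\varphi_-/2\}$$
are disjoint, because $|u_j-u_{j'}|\ge|j-j'|\varphi_-$.

If $j\ne n$, then $0\notin O_j$. So $|u_j|=m\varphi_-/2$ at the left endpoint of each component of $O_j$. By $(*)$ and the Remez inequality, the set where $|u_j|\le\epsilon$ occupies a proportion $O(m^{-1/d})$ of each component. Hence all the indices $j\ne n$ together account for a set of $\theta$ of measure $o(\theta_*)$.

It follows that (9.1) holds with $j=n$ on a set of measure at least $\theta_*/4$. By $(*)$ and the Remez inequality again, $M_n(\theta_*)=o(1)$. This holds for all but $o(h)$ indices $n$, so $\mathcal E(\theta_*)\to0$. This contradicts $\mathcal E(\theta_*)=\frac12$ and proves Theorem 1.3. ∎
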